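\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{prob}{Problem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\mt}{\mathfrak{mt}}
\newcommand{\dmrd}{\mathfrak{dmrd}}
\newcommand{\grtmd}{\mathfrak{grtmd}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gl}{Gl}

\title[Polylogarithms at roots of unity]{Cohomological dimension of the Lie algebras of multiple polylogarithms at roots of unity}
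\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The motivic relations between values of multiple polylogarithms at $N$-th roots of unity are governed by a graded Lie algebra $\fg_N$. Racinet asked for which $N$ its natural generators are free. They are free when $N$ is a power of $2$ or $3$, and they are not when $N$ is a prime $\geq5$.

We bound the failure of freeness at every level $N\geq2$: the cohomological dimension of $\fg_N$ is finite, and at most $\sum_{p\mid N}(p-1)$. The bound does not depend on the exponents of the primes in $N$. It also holds for Enriquez's cyclotomic Grothendieck--Teichm\"uller Lie algebra with distribution relations, which is therefore free when $N$ is a power of $2$.
\end{abstract}

\maketitle

\section{Introduction}

The multiple polylogarithms
\[
L_{s_1,\dots,s_r}(z_1,\dots,z_r)=\sum_{n_1>\dots>n_r>0}\frac{z_1^{n_1}\cdots z_r^{n_r}}{n_1^{s_1}\cdots n_r^{s_r}},
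\]
evaluated on the group $\mu_N$ of $N$-th roots of unity, are periods of the fundamental groupoid of $\mathbb P^1\setminus(\{0,\infty\}\cup\mu_N)$. Racinet \cite{Rac} showed that their double shuffle and distribution relations are controlled by a graded Lie algebra $\dmrd_0$. He constructed irreducible elements $\psi_{n,\iota}$ of it, indexed by a weight $n$ and a complex embedding $\iota$ of $\mu_N$. His paper ends by asking for which $N$ these elements generate $\dmrd_0$, for which $N$ they are free, and whether $\mathfrak{dmr}_0=\mathfrak{grt}_1$ when $N=1$. We are concerned with the question of freeness.

\subsection{Relations between the generators, an example}\label{ssec_ex}
The elements in question are Lie polynomials in letters $x$ and $y_\s$ ($\s\in\mu_N$), and their bracket is the Ihara bracket $\langle\cdot,\cdot\rangle$ of \ref{ssec_ihara}. Let $N=5$ and let $\zeta$ generate $\mu_5$. The two generators of weight one satisfy
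\[
\langle y_\zeta+y_{\zeta^4},\,y_{\zeta^2}+y_{\zeta^3}\rangle=0 .
\]
For a prime $p\geq5$, Goncharov \cite{Gon} found $(p^2-1)/24$ independent relations of weight two, by comparison with the cohomology of the modular curve $Y_1(p)$.

Once there are relations, there may be relations between the relations, and so on. The cohomological dimension measures how long this continues. A positively graded Lie algebra is free if and only if its cohomological dimension is at most one.

\subsection{Motivic aspects}
Let $\fg_N$ be the graded Lie algebra through which the unipotent motivic Galois group acts on the fundamental groupoid \cite{DG}. Over $\C$, it is generated by its part of weight one and by the $\psi_{n,\iota}$ \cite[\S5.3]{Rac}.

Deligne \cite{Del} proved that $\fg_N$ is free for $N=2,3,4,8$, Brown \cite{Br} for $N=1$, and Hirose \cite{Hi2} for all powers of $2$ and of $3$. At a general level, Goncharov's work relates the homology of $\fg_N$ in low depth $r$ to the cohomology of congruence subgroups of $\mathrm{GL}_r(\Z)$. We know of no earlier bound on this homology that holds in all weights at such a level.

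The algebra $\fg_N$ lies in a Lie algebra defined by explicit equations, Enriquez's $\grtmd_{(\bar1,1)}(N)$ \cite{En}, which we write $\grtmd(N)$. The two are equal for $N=2$ by Hirose \cite{Hi1}. They are equal for $N=1$ by the recent proof of the Deligne--Drinfeld conjecture \cite{OA,Wi,Hi3}.

\subsection{Main result}
We prove that, for every $N\geq2$,
\[
\cd\fg_N\ \leq\ \cd\grtmd(N)\ \leq\ \sum_{p\mid N}(p-1),
\]
where the sum runs over the distinct primes dividing $N$. More precisely, if $N=p^kM$ with $M$ prime to $p$, the kernel of the map from level $N$ to level $M$ has cohomological dimension at most $p-1$. For $p=2$ this kernel is free. The full statement is Theorem \ref{theo}.

This falls short of a solution of Racinet's problems. It does not determine the set of $N$ for which $\fg_N$ is free, and it says nothing about the part of $\dmrd_0$ outside $\grtmd(N)$. We do not claim that the bound is optimal for odd $p$.

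\subsection{Proof}
In Section \ref{sec_descr}, we extract a gluing formula from the mixed pentagon equation. It describes what happens when one set of roots of unity moves relative to another. In Section \ref{sec_filt}, we show that this formula respects a filtration coming from the augmentation ideal of a $p$-group.

In Section \ref{sec_free}, we add the cosets of a subgroup of index $d$ one at a time. Each new coset contributes a subalgebra of a free Lie algebra, so there are $d-1$ free layers. In Section \ref{sec_red}, we reduce modulo $p$. The distribution relation then forces all leading terms to vanish on the subgroup of index $p$, and only $p-1$ layers remain, whatever the exponent of $p$ in $N$.

Several ideas are borrowed. Reduction modulo a prime dividing the level is Deligne's method \cite{Del}, which Hirose \cite{Hi2} extended to higher powers of $2$ and $3$. The passage from a free Lie algebra in characteristic $2$ to one over $\Q$, by the Shirshov--Witt theorem and semicontinuity of homology, is taken from Willwacher \cite[\S4]{Wi}. The layers imitate the classical decomposition of the pure braid Lie algebra.

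\subsection{Terminology, notation, reminders}\label{ssec_conv}
The letter $\kk$ denotes a field, and $\Lie(Z)$ the free Lie algebra on a set $Z$. A \emph{substitution} is a morphism defined by its values on the letters. The \emph{weight} is the grading in which every letter has degree one. Graded Lie algebras are concentrated in positive weights, with components of finite dimension.

We use the following standard facts about a graded Lie algebra $\fp$.
\begin{itemize}
\item Its cohomological dimension $\cd\fp$ is the supremum of the $i$ such that $H_i(\fp,\kk)\neq0$. It is free if and only if $\cd\fp\leq1$.
\item Subalgebras have cohomological dimension at most $\cd\fp$. Subalgebras of free Lie algebras are free, over any field (Shirshov--Witt, \cite[Theorem 2.5]{Reu}).
\item If $\fn$ is an ideal, then $\cd\fp\leq\cd\fn+\cd(\fp/\fn)$, by the Hochschild--Serre spectral sequence.
\end{itemize}
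We call $\fp$ \emph{poly-free of length at most $c$} if there is a chain $\fp=\fa_1\supset\dots\supset\fa_{c+1}=0$ in which each term is an ideal of the preceding one, with free (possibly zero) quotient. This implies $\cd\fp\leq c$.

\section{Combinatorial description of the relations}\label{sec_descr}

\subsection{The Ihara bracket}\label{ssec_ihara}
Let $\G$ be a cyclic group of order $N$, written multiplicatively, and put $\mt_\G=\Lie(x,\ y_\s:\s\in\G)$. In the notation of \cite{Rac}, $x=x_0$ and $y_\s=-x_\s$; we keep only the Lie polynomials of the algebra called $\mt$ there.

Let $t_\s$ be the substitution $x\mapsto x$, $y_\tau\mapsto y_{\s\tau}$. For $\psi\in\mt_\G$, let $d_\psi$ be the derivation with $d_\psi x=0$ and $d_\psi y_\s=[y_\s,t_\s\psi]$. The Ihara bracket is
\[
\langle\psi,\chi\rangle=[\psi,\chi]+d_\psi\chi-d_\chi\psi .
\]
It is defined over $\Z$, and $y_1$ is central for it. Subalgebras of $\mt_\G$ are always understood for this bracket.

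For $A\subset\G$, the \emph{restriction} $\psi|_A$ is obtained by setting $y_\s=0$ for all $\s\notin A$. Since $(t_\s\psi)|_A=t_\s(\psi|_{\s^{-1}A})$, we have
\begin{equation}\label{eq_res}
\langle\psi,\chi\rangle|_A=[\psi|_A,\chi|_A]+d^A_\psi(\chi|_A)-d^A_\chi(\psi|_A),
\end{equation}
where $d^A_\psi$ is the derivation given by
\begin{equation}\label{eq_dA}
d^A_\psi x=0,\qquad d^A_\psi y_\s=\bigl[y_\s,\,t_\s(\psi|_{\s^{-1}A})\bigr]\quad(\s\in A).
\end{equation}
In particular, restriction to a subgroup $H$ is a morphism $\mt_\G\to\mt_H$.

\subsection{The gluing operator}\label{ssec_glue}
Let $P,Q$ be disjoint subsets of $\G$ with $1\in P$, and put $R=QP^{-1}$. Then $Q\subset R$ and $1\notin R$. Put
\[
F=\Lie(x,\ y_\s:\s\in P\cup Q),\qquad y_P=\sum_{\alpha\in P}y_\alpha .
\]
For $\s\in\G$, let $u_\s=y_\s$ if $\s\in P$ and $u_\s=0$ otherwise. Let $v_\s=y_\s$ if $\s\in Q$ and $v_\s=0$ otherwise.

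The free Lie algebra $B=\Lie(\xi,\ w_\beta:\beta\in R)$ acts on $F$ by the derivations
\begin{equation}\label{eq_action}
\begin{aligned}
{}[\xi,x]&=0,&[\xi,u_\alpha]&=[u_\alpha,x],&[\xi,v_\gamma]&=[y_P,v_\gamma],\\
[w_\beta,x]&=0,&[w_\beta,u_\alpha]&=[u_\alpha,v_{\alpha\beta}],&[w_\beta,v_\gamma]&=[v_\gamma,u_{\gamma\beta^{-1}}].
\end{aligned}
\end{equation}
For $\lambda\in\Lie(x,\ y_\beta:\beta\in R)$, define an element of $F\rtimes B$ by
\[
\Gl_{P,Q}(\lambda)=\lambda\bigl(x+\xi,\ (v_\beta+w_\beta)_{\beta\in R}\bigr)-\lambda\bigl(\xi,\ (w_\beta)_{\beta\in R}\bigr).
\]
Its image in $B$ is zero, so it lies in $F$. The operator $\Gl_{P,Q}$ is linear and defined over $\Z$.

\subsection{The three relations}
Let $\theta$ be the involutive substitution
\[
x\mapsto-x-\sum_{\s\in\G}y_\s,\qquad y_\s\mapsto y_{\s^{-1}} .
\]
For a divisor $e$ of $N$, let $\G^e$ be the subgroup of $e$-th powers, and let $\pi_e$ be the substitution $x\mapsto ex$, $y_\s\mapsto y_{\s^e}$. We consider the following conditions on $\psi\in\mt_\G$, called \emph{gluing}, \emph{octagon} and \emph{distribution}:
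\begin{align}
\psi|_{P\cup Q}&=\psi|_P+\Gl_{P,Q}\bigl(\psi|_{QP^{-1}}\bigr)&&\text{for all $P,Q$ as in \ref{ssec_glue}},\tag{G}\\
t_\s(\psi-\theta\psi)&=\psi-\theta\psi&&\text{for all }\s\in\G,\tag{O}\\
\pi_e\psi&\equiv\psi|_{\G^e}\pmod{\kk y_1}&&\text{for all }e\mid N.\tag{D}
\end{align}
The element $y_1$ satisfies all three.

\begin{defi}
A graded subalgebra of $\mt_\G(\Q)$ is \emph{admissible} if its elements satisfy (G), (O) and (D), and their coefficients of $x$ and of $y_1$ are zero.
\end{defi}

\begin{prop}\label{prop_stable}
The image of an admissible subalgebra under restriction to a subgroup $H$ is admissible in $\mt_H$.
\end{prop}

\begin{proof}
Condition (G) for $\psi|_H$ is condition (G) for $\psi$ with $P,Q\subset H$. Restriction to $H$ commutes with $\theta$ and with $t_\s$ for $\s\in H$, which gives (O). Finally, write $H=\G^e$ and let $e'$ divide $N/e$. Modulo $\Q y_1$, we have $\pi_{e'}(\psi|_H)\equiv\pi_{ee'}\psi\equiv\psi|_{H^{e'}}$.
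\end{proof}

\subsection{The mixed pentagon}
We recall what we need from Enriquez \cite{En}; see also \cite{EF}. His Lie algebra $\mathfrak t_{4,N}$ has generators $t^{1i}$ and $t(\s)^{ij}$, for distinct $i,j\in\{2,3,4\}$ and $\s\in\G$. Put
\[
x=t^{12},\quad u_\s=t(\s)^{23},\quad v_\s=t(\s)^{24},\quad w_\s=t(\s)^{34},\quad\xi=t^{13}+\sum_\s u_\s .
\]
These elements generate the semidirect product of free Lie algebras
\[
\mathfrak s=\Lie(x,\ u_\s,\ v_\s:\s\in\G)\rtimes\Lie(\xi,\ w_\s:\s\in\G).
\]
The action is given by the formulas \eqref{eq_action}, with all indices running over $\G$ and with $\sum_\s u_\s$ in place of $y_P$.

The algebra $\grtmd(N)$ is a graded subalgebra of $\mt_\G(\Q)$, up to the sign of the bracket. Its elements $\psi$ have no term in $x$ or $y_1$. They satisfy (O), (D), a condition of speciality that we shall not use, and the mixed pentagon equation in $\mathfrak s$:
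\begin{equation}\label{eq_pent}
\psi(x,u+v)+\psi(\xi,w)=\varphi(u_1,w_1)+\psi(x+\xi,v+w)+\psi(x,u).
\end{equation}
Here $\varphi=\psi|_{\{1\}}$, and $u$ stands for the family $(u_\s)$, and likewise for $v$ and $w$.

The generating series of the values at $N$-th roots of unity is a point of Enriquez's torsor under the corresponding group. Hence the $\psi_{n,\iota}$ lie in $\grtmd(N)\otimes\C$. In weight one, the equations only require the coefficients to be even in $\s$ and to satisfy (D). Thus $\fg_N\subset\grtmd(N)$.

\begin{prop}\label{prop_adm}
The algebras $\grtmd(N)$ and $\fg_N$ are admissible.
\end{prop}

\begin{proof}
We must deduce (G) from \eqref{eq_pent}. In $\mathfrak s$, send to zero the $u_\alpha$ with $\alpha\notin P$, the $v_\gamma$ with $\gamma\notin Q$, and the $w_\beta$ with $\beta\notin R$. We claim that this defines a morphism $\mathfrak s\to F\rtimes B$.

Indeed, each derivation in \eqref{eq_action} sends every letter into the ideal generated by that letter, so it descends to $F$. Moreover, $w_\beta$ acts on $F$ by zero unless $\alpha\beta\in Q$ for some $\alpha\in P$, that is, unless $\beta\in R$.

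Apply this morphism to \eqref{eq_pent}. Since $1\notin R$ and $\varphi$ has no linear term, $\varphi(u_1,w_1)$ goes to zero. The terms $\psi(x,u+v)$ and $\psi(x,u)$ go to $\psi|_{P\cup Q}$ and $\psi|_P$. Since $Q\subset R$, the difference $\psi(x+\xi,v+w)-\psi(\xi,w)$ goes to $\Gl_{P,Q}(\psi|_R)$.
\end{proof}

\subsection{Detailed statement}

\begin{theo}\label{theo}
Let $N\geq2$, and let $\fp\subset\mt_\G(\Q)$ be admissible, for instance $\fp=\grtmd(N)$ or $\fp=\fg_N$.
\begin{enumerate}
\item[(i)] If $H\subset\G$ has index $d$, the kernel of restriction from $\fp$ to $H$ is poly-free of length at most $d-1$.
\item[(ii)] Let $N=p^kM$, with $p$ prime, $k\geq1$ and $p\nmid M$. The kernel of restriction from $\fp$ to the subgroup of order $M$ has cohomological dimension at most $p-1$. If $M=1$, the same bound holds for $\fp$ itself.
\item[(iii)] We have $\cd\fp\leq\sum_{p\mid N}(p-1)$.
\end{enumerate}
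\end{theo}

\section{Formal study of a filtration}\label{sec_filt}

\subsection{Definitions}\label{ssec_order}
In this section and the next, $\Pi$ is a subgroup of $\G$. We assume either that $\Pi$ is trivial, or that $\kk$ has characteristic $p$ and $\Pi$ is a $p$-group. In both cases the augmentation ideal $\fm$ of $\kk[\Pi]$ is nilpotent. A subset of $\G$ is \emph{stable} if it is a union of cosets of $\Pi$.

For $f=\sum f_\s\s\in\kk[\G]$, put $y_f=\sum f_\s y_\s$. Choose a generator $h$ of $\Pi$ and representatives $c$ of its cosets. The elements
\[
x\qquad\text{and}\qquad y_{c(h-1)^a}\quad(0\leq a<|\Pi|)
\]
freely generate the free Lie algebra underlying $\mt_\G$. Give $x$ order $0$ and $y_{c(h-1)^a}$ order $a$.

The \emph{order} $\nu(\psi)$ is the least total order of a term of $\psi$, with $\nu(0)=\infty$. The resulting decreasing filtration does not depend on the choices, because $\nu(y_f)\geq a$ means that $f\in\fm^a\kk[\G]$. It is finite in each weight. For the ordinary bracket, the associated graded Lie algebra is again free. If $\Pi$ is trivial, every nonzero element has order $0$.

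\subsection{Estimates}

\begin{prop}\label{prop_est}
Let $A$, $P$, $Q$ be stable subsets of $\G$, with $P,Q$ as in \ref{ssec_glue}, and let $\psi\in\mt_\G(\kk)$.
\begin{enumerate}
\item[(a)] We have $\nu(\psi|_A)\geq\nu(\psi)$, $\ \nu(t_\s\psi)=\nu(\psi)$, and $\nu\bigl((\theta\psi)|_A\bigr)=\nu(\psi|_{A^{-1}})$.
\item[(b)] The derivation $d^A_\psi$ raises the order by at least $\min_{\s\in A}\nu(\psi|_{\s^{-1}A})$.
\item[(c)] We have $\nu(\Gl_{P,Q}(\lambda))\geq\nu(\lambda)$ for every $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
The $a$-th power of the augmentation ideal of $\kk[\Pi\times\Pi]$ is $\sum_{i+j=a}\fm^i\otimes\fm^j$. Group homomorphisms respect powers of augmentation ideals. We use these two facts throughout.

(a) Restriction to $A$ kills some of the generators chosen in \ref{ssec_order} and fixes the others. Translations and inversion preserve each $\fm^a\kk[\G]$. This gives the first two assertions. For the third, $(\theta\psi)|_A$ is the image of $\psi|_{A^{-1}}$ under the isomorphism
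\[
x\mapsto-x-\sum_{\s\in A}y_\s,\qquad y_\s\mapsto y_{\s^{-1}}\quad(\s\in A^{-1}).
\]
Since $x$ has order $0$, this isomorphism and its inverse both respect the filtration.

(b) The automorphism $t_h$ induces the identity on the associated graded, as one sees on the generators. So $t_h-1$ raises the order by at least one. Extending $\s\mapsto t_\s$ linearly, $t_f$ raises the order by at least $j$ when $f\in\fm^j$.

Let $c\in A$ and put $\eta=t_c(\psi|_{c^{-1}A})$. Since $A$ is stable, \eqref{eq_dA} gives $d^A_\psi y_{c\tau}=[y_{c\tau},t_\tau\eta]$ for all $\tau\in\Pi$. For $f\in\fm^a$, write $\sum f'\otimes f''$ for its image under the diagonal of $\Pi$, with $f'\otimes f''\in\fm^i\otimes\fm^j$ and $i+j=a$ in each term. Then
\[
d^A_\psi y_{cf}=\sum\,[y_{cf'},t_{f''}\eta]
\]
has order at least $a+\nu(\eta)$. The Leibniz rule gives the assertion.

(c) The set $R$ is stable. Filter $B$ in the same way as $F$, with $\xi$ in place of $x$ and $w_\beta$ in place of $y_\beta$. We check that $F\rtimes B$ is a filtered Lie algebra.

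By \eqref{eq_action}, $\xi$ does not lower the order. Now fix a coset of $\Pi$ in $R$ and a coset of $\Pi$ in $P$ or in $Q$. On the corresponding letters, the second line of \eqref{eq_action} is either zero, or it is the bracket of $F$ composed with one of the automorphisms
\[
(\tau,\tau')\mapsto(\tau,\tau\tau'),\qquad(\tau,\tau')\mapsto(\tau,\tau\tau'^{-1})
\]
of $\Pi\times\Pi$. Hence $\nu([w_f,y_{f'}])\geq\nu(w_f)+\nu(y_{f'})$, as required.

The two substitutions defining $\Gl_{P,Q}$ do not lower the order of any generator. So they respect the filtrations, and so does their difference.
\end{proof}

By (b) with $A=\G$, the Ihara bracket respects the filtration. A graded subalgebra $\fp\subset\mt_\G(\kk)$ therefore has an associated graded Lie algebra $\gr\fp$. By (a), restriction to a stable subset $A$ is defined on $\gr\fp$. The class in $\gr^m\fp$ of an element $\psi$ has zero restriction to $A$ if and only if $\nu(\psi|_A)>m$.

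\section{Free quotients}\label{sec_free}

This section proves the following statement, which is the main step.

\begin{prop}\label{prop_chain}
Let $\fp\subset\mt_\G(\kk)$ be a graded subalgebra whose elements satisfy \textup{(G)} and \textup{(O)}. Let $H$ be a subgroup of index $d$ containing $\Pi$. The kernel of restriction from $\gr\fp$ to $H$ is poly-free of length at most $d-1$.
\end{prop}

\subsection{Intervals of cosets}
Let $g$ generate $\G$. For integers $a\leq b$, put
\[
[a,b]=g^aH\cup g^{a+1}H\cup\dots\cup g^bH .
\]
We call this stable set an \emph{interval of length} $b-a+1$, and say that it is \emph{based} if $a\leq0\leq b$.

For $1\leq j\leq d$, let $\fa_j\subset\gr\fp$ be the subspace of elements with zero restriction to every based interval of length $j$. It is graded by weight and by order. The space $\fa_1$ is the kernel in Proposition \ref{prop_chain}, and $\fa_d=0$ because an interval of length $d$ is all of $\G$.

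\subsection{The morphisms}

\begin{prop}\label{prop_hom}
The space $\fa_j$ is a subalgebra of $\gr\fp$. Restriction to $[1,j]$ is a morphism
\[
\lambda_j:\ \fa_j\longrightarrow\gr\Lie(x,\ y_\s:\s\in[1,j]),
\]
where the target is a free Lie algebra with its ordinary bracket.
\end{prop}

\begin{proof}
Let $\psi,\chi\in\fp$ represent elements of $\fa_j$ of orders $m$ and $m'$. Let $A$ be any interval of length $j$. For $\s\in A$, the set $\s^{-1}A$ is a based interval of length $j$.

By Proposition \ref{prop_est}(b), $d^A_\psi$ therefore raises the order by more than $m$, and $d^A_\chi$ by more than $m'$. Formula \eqref{eq_res} gives
\[
\langle\psi,\chi\rangle|_A\equiv[\psi|_A,\chi|_A]
\]
modulo terms of order greater than $m+m'$. Taking $A$ based shows that $\fa_j$ is a subalgebra. Taking $A=[1,j]$ shows that $\lambda_j$ is a morphism.
\end{proof}

\subsection{Their kernels}

\begin{prop}\label{prop_ker}
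For $1\leq j<d$, the kernel of $\lambda_j$ is $\fa_{j+1}$.
\end{prop}

\begin{proof}
We have $\fa_{j+1}\subset\fa_j$, and $\lambda_j$ vanishes on $\fa_{j+1}$ because $[1,j]\subset[0,j]$.

Conversely, let $\psi\in\fp$ represent an element of order $m$ in the kernel. Call a stable set $A$ \emph{null} if $\nu(\psi|_A)>m$. By hypothesis, $[1,j]$ and all based intervals of length at most $j$ are null. We must show that $[-a,b]$ is null whenever $a,b\geq0$ and $a+b=j$.

By (G) and Proposition \ref{prop_est}(c), the following rule holds for disjoint stable sets $P\ni1$ and $Q$:
\begin{equation}\label{eq_rule}
\text{if $P$ and $QP^{-1}$ are null, then $P\cup Q$ is null.}
\end{equation}

Suppose first that $b\geq1$. Take $P=[-a,0]$ and $Q=[1,b]$. These sets are disjoint, since $j<d$. The interval $P$ is based and has length $a+1\leq j$, and $QP^{-1}=[1,j]$. By \eqref{eq_rule}, $[-a,b]$ is null.

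It remains to treat $[-j,0]$. Put $\alpha=\psi-\theta\psi$. The interval $[0,j-1]$ and its inverse are null, so Proposition \ref{prop_est}(a) gives $\nu(\alpha|_{[0,j-1]})>m$. By (O), $\alpha$ is invariant under $t_g$, whence $\nu(\alpha|_{[1,j]})>m$.

Since $[1,j]$ is null, it follows that $\nu\bigl((\theta\psi)|_{[1,j]}\bigr)>m$. By Proposition \ref{prop_est}(a) again, $[-j,-1]$ is null. Now apply \eqref{eq_rule} with $P=H$ and $Q=[-j,-1]$, for which $QP^{-1}=Q$. This shows that $[-j,0]$ is null.
\end{proof}

\subsection{Proof of Proposition \ref{prop_chain}}
By Propositions \ref{prop_hom} and \ref{prop_ker}, $\fa_{j+1}$ is an ideal of $\fa_j$, and $\fa_j/\fa_{j+1}$ embeds in a free Lie algebra. This quotient is free by the Shirshov--Witt theorem. The chain $\fa_1\supset\dots\supset\fa_d=0$ has $d-1$ steps.\qed

\section{Reduction modulo $p$}\label{sec_red}

Let $\fp\subset\mt_\G(\Q)$ be admissible, and write $N=p^kM$ as in Theorem \ref{theo}(ii). Let $H=\G^p$, let $\Pi\subset H$ be the subgroup of order $p^{k-1}$, and let $\G_M$ be the subgroup of order $M$. Put
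\[
\fn=\{\psi\in\fp:\psi|_{\G_M}=0\}\quad\text{if }M>1,\qquad\quad\fn=\fp\quad\text{if }M=1 .
\]
Our aim is to show that $\cd\fn\leq p-1$.

\subsection{A lattice}\label{ssec_lattice}
Let $q:\mt_H\to\mt_{H/\Pi}$ be the substitution $x\mapsto x$, $y_\s\mapsto y_{\s\Pi}$. The kernel of $\s\mapsto\s^{p^{k-1}}$ on $H$ is $\Pi$. Over $\Q$, the substitution $\pi_{p^{k-1}}$ of $\mt_H$ is therefore $q$ followed by an injective substitution. Condition (D) for $\psi|_H$, which holds by Proposition \ref{prop_stable}, now gives
\begin{equation}\label{eq_q}
\psi|_{\G_M}=0\quad\Longrightarrow\quad q(\psi|_H)\in\Q y_\Pi\qquad(\psi\in\fp).
\end{equation}

The hypothesis of \eqref{eq_q} holds for every $\psi\in\fn$ of weight one. This includes the case $M=1$, since $\psi$ has no term in $x$ or $y_1$. For such $\psi$, write $q(\psi|_H)=c(\psi)y_\Pi$. Extend $c$ by zero to the higher weights.

The map $\psi\mapsto\psi-c(\psi)y_1$ is injective on $\fn$. It is a morphism of Lie algebras, because $y_1$ is central and $c$ vanishes on brackets. Let $\fn'$ be its image. The elements of $\fn'$ still satisfy (G), (O) and (D). Put
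\[
L=\fn'\cap\mt_\G(\Z_{(p)}),\qquad\bar L=L/pL .
\]
The lattice $L$ is saturated, so $\bar L$ is a graded subalgebra of $\mt_\G(\F_p)$. Its elements satisfy (G), (O) and (D), since these conditions have integer coefficients. We filter $\bar L$ by the order attached to $\Pi$ in \ref{ssec_order}.

\subsection{Leading terms}

\begin{prop}\label{prop_lead}
Every element of $\gr\bar L$ has zero restriction to $H$.
\end{prop}

\begin{proof}
Let $\psi\in\bar L$ be nonzero and homogeneous for the weight, and put $m=\nu(\psi)$. We must show that $\nu(\psi|_H)>m$. By (D), there is $\rho\in\F_p$ such that
\begin{equation}\label{eq_Dp}
\psi|_H=\pi_p\psi+\rho y_1,
\end{equation}
and $\rho=0$ unless the weight is one. Over $\F_p$, the substitution $\pi_p$ sends $x$ to $0$.

Suppose that $m>0$. The endomorphism $\s\mapsto\s^p$ of $\F_p[\G]$ sends $h-1$ to $h^p-1=(h-1)^p$. Hence $\nu(\pi_p\psi)\geq pm>m$. Both $\psi|_H$ and $\pi_p\psi$ have positive order, whereas $y_1$ has order zero. So $\rho=0$, and $\nu(\psi|_H)>m$.

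Suppose that $m=0$. The elements of positive order in $\mt_H(\F_p)$ form the kernel of $q$, so we must show that $q(\psi|_H)=0$. If $M>1$, or if the weight is one, this already holds on $L$, by \eqref{eq_q} and the definition of $\fn'$.

There remains the case where $M=1$ and the weight is at least two. Then $H=\Pi$, and by \eqref{eq_Dp} the element $\psi|_H$ does not involve $x$. Thus $q(\psi|_H)$ is a Lie polynomial of weight at least two in the single letter $y_\Pi$, and it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{theo}}
Part (i) is Proposition \ref{prop_chain} with $\kk=\Q$ and $\Pi$ trivial.

For (ii), the subgroup $H$ has index $p$. By Propositions \ref{prop_lead} and \ref{prop_chain}, the whole of $\gr\bar L$ is poly-free of length at most $p-1$. Hence $H_i(\gr\bar L,\F_p)=0$ for $i\geq p$.

Fix a weight $n$. In that weight, the Chevalley--Eilenberg complex of $L$ is a finite complex of finitely generated free $\Z_{(p)}$-modules. Tensored with $\Q$, it is the complex of $\fn'\simeq\fn$. Reduced modulo $p$, it is the complex of $\bar L$, which has a finite filtration whose associated graded is the complex of $\gr\bar L$. Therefore
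\[
\dim_\Q H_i(\fn,\Q)_n\ \leq\ \dim_{\F_p}H_i(\bar L,\F_p)_n\ \leq\ \dim_{\F_p}H_i(\gr\bar L,\F_p)_n .
\]
The right side is zero for $i\geq p$, so $\cd\fn\leq p-1$. When $M=1$, the kernel of restriction is a subalgebra of $\fn=\fp$ and satisfies the same bound.

We prove (iii) by induction on the number of primes dividing $N$. If there is only one, the assertion is part of (ii). Otherwise write $N=p^kM$ with $M>1$. By Proposition \ref{prop_stable}, the quotient $\fp/\fn$ is admissible of level $M$. Hence
\[
\cd\fp\leq\cd\fn+\cd(\fp/\fn)\leq(p-1)+\sum_{\ell\mid M}(\ell-1),
\]
where $\ell$ runs over the primes dividing $M$.\qed

\subsection{Consequences}

\subsubsection{Freeness}
Taking $p=2$ in Theorem \ref{theo}(ii) gives the following.

\begin{cor}\label{cor_free}
For every $k\geq1$, the Lie algebra $\grtmd(2^k)$ is free. For every odd $M$, the kernels of restriction to $\mu_M$ in $\grtmd(2^kM)$ and in $\fg_{2^kM}$ are free.
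\end{cor}

Brackets of elements of $\grtmd(N)$ have no term of degree one in the $y_\s$. A family of homogeneous elements whose terms of degree one are linearly independent is thus independent modulo brackets, and in a free graded Lie algebra such a family is free. For $N=2^k$, this recovers the freeness of Racinet's generators, due to Deligne \cite{Del} for $k\leq3$ and to Hirose \cite{Hi2} in general.

Hirose also proved that $\fg_{3^b}$ is free. With Corollary \ref{cor_free}, this gives $\cd\fg_N\leq2$ for all $N=2^a3^b$.

\subsubsection{Higher extensions}
Let $\mathcal C_N$ be the Tannakian category generated by $\Q(1)$ and the motivic fundamental groupoid of $\mathbb P^1\setminus(\{0,\infty\}\cup\mu_N)$. It is equivalent to the category of finite-dimensional graded representations of $\fg_N$. Its extension groups are computed by the cohomology of $\fg_N$.

\begin{cor}
For $N\geq2$, the groups $\mathrm{Ext}^i$ vanish in $\mathcal C_N$ for all $i>\sum_{p\mid N}(p-1)$.
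\end{cor}

\subsubsection{Prime level}
Let $N=p\geq5$ be prime. The part $V$ of weight one of $\fg_p$ is spanned by the $y_\s+y_{\s^{-1}}$ with $\s\neq1$. Put $C=\sum_{\s\in\G}y_\s$, so that $e=C-y_1$ lies in $V$. For $f\in V$ we have $d_fC=0$ and $d_Cf=[f,C]$. Hence $\langle e,f\rangle=0$. For $p=5$, this is the relation of \ref{ssec_ex}.

By Goncharov's result \cite{Gon}, the kernel of the bracket on $\Lambda^2V$ has dimension $(p^2-1)/24$. This exceeds the dimension $(p-3)/2$ of $e\wedge V$ by $(p-5)(p-7)/24$. For $p\geq11$, the kernel therefore contains an element $r\notin e\wedge V$. Then $e\wedge r$ is a nonzero $3$-cycle of weight three, and there are no $4$-chains in that weight.

\begin{cor}
For every prime $p\geq5$, we have $2\leq\cd\fg_p\leq p-1$. For $p\geq11$, we have $\cd\fg_p\geq3$.
\end{cor}

\begin{prob}
What is the cohomological dimension of $\fg_p$? Is $\cd\fg_N$ bounded independently of $N$?
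\end{prob}

Our proof of (G) uses the mixed pentagon equation, so the argument does not apply to the double shuffle Lie algebra.

\begin{prob}
Does Racinet's Lie algebra $\dmrd_0$ have finite cohomological dimension?
\end{prob}

\end{document}
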